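# Huber's Leverage Conjecture and Quantile Regression with Many Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear model with $N$ observations, $p$ parameters and largest leverage $h$. Huber conjectured that $hp\to0$ is enough for every contrast of an M-estimator to be asymptotically normal. We prove this for arbitrary designs and for a class of convex losses that contains the smooth robust losses, Huber's loss and the check loss. For regression quantiles in balanced designs, the condition becomes $p^2/N\to0$, whereas earlier general results need $p^3/N\to0$. We also derive a representation with explicit bias terms when $hp$ is only bounded, which shows that Huber's condition is sharp. As an application, we find the limit law of unsmoothed quantile regression in panels with individual effects, or with individual and time effects, when the two dimensions are of the same order.

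## 1 Introduction

Regression models often have a number of parameters that grows with the sample. Series regressions add basis functions, while panel and network models attach a parameter to each individual, period or node. A basic question is how many parameters can be fitted before the usual normal approximation fails.

For least squares it is enough that the largest leverage $h$ tends to zero. For M-estimators with a smooth score, Huber (1973) proved normality of all contrasts under $hp^2\to0$, and Yohai and Maronna (1979) weakened this to $hp^{3/2}\to0$. Huber (1981, Section 7.4) conjectured that $hp\to0$ suffices. In a balanced design, where $h\asymp p/N$, this means $p^2/N\to0$. Portnoy (1985) and Mammen (1989) reached and passed that rate for smooth scores under further conditions on the design.

Much less is known when the score jumps, as it does for the regression quantiles of Koenker and Bassett (1978). The general results that we know require $p^3/N\to0$ with additional logarithmic factors, or more [Welsh (1989), He and Shao (2000), Belloni et al. (2019)]. He et al. (2023) reach $p^{8/3}/N\to0$ by smoothing the loss, which changes the estimator. Better rates are available for special structures, such as local bases [Chao et al. (2017)] and Gaussian designs independent of the errors [El Karoui et al. (2013)].

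The same gap appears with fixed effects. For smooth criteria, the incidental parameter bias is understood in panels with $n$ individuals and $T\asymp n$ periods, and in networks [e.g., Fernández-Val and Weidner (2016), Graham (2017), Yan, Li and Zhang (2026)]. For quantile regression with individual effects [Koenker (2004)], Kato et al. (2012) proved normality under $n^2(\log n)^3/T\to0$. Galvao et al. (2020) improved this to $n(\log T)^2/T\to0$. Galvao and Kato (2016) treated $n\asymp T$ after smoothing the loss. To our knowledge, the limit law of the unsmoothed estimator for $n\asymp T$ has remained open, with or without time effects.

Our starting point is Yan's (2018) analysis of moment equations in network models. There the node parameters are controlled coordinate by coordinate, using a Newton contraction and a diagonal approximation to the inverse Jacobian. They are then profiled out, and an expansion of the profiled equation reveals the bias. We show that a nonsmooth M-estimator also solves a smooth moment equation, up to an error that is small in each fixed direction. This lets us run the contraction in the maximum over coordinates of the $L^2$ norm. We bound the error by a second-order integration by parts, in the spirit of Stein (1981) and Bellec and Zhang (2021).

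This paper makes three contributions. First, we prove Huber's conjecture, with no other design condition and with jumps allowed in the score. Second, we identify the bias of regression quantiles when $hp$ is bounded. Third, we obtain the limit law of quantile regression with one-way or two-way fixed effects when $n\asymp T$. The last step uses the exact density of regression quantiles, which is due to Koenker and Bassett (1978) and was exploited for fixed $p$ by Portnoy (2012).

Sections 2 and 3 describe the model and the estimator. Section 4 states the general results, Section 5 applies them, and Section 6 discusses their scope. All proofs are in Section 7.

## 2 Model

We observe
$$y_i=x_i^\top\theta^*+\varepsilon_i,\qquad i=1,\dots,N,$$
where the errors are independent and the $N\times p$ design matrix $X$ is nonrandom with rank $p$. Let $\mathcal M$ be its column space, $H$ the orthogonal projection on $\mathcal M$, and $h=\max_iH_{ii}$. The design and the error laws may change with $N$. The loss $\rho$ is a fixed convex function with right derivative $\psi$, and the constants below do not depend on $N$.

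**Condition 1.** The score is bounded and $\psi=\psi_0+\psi_1$, with both parts nondecreasing. The function $\psi_1$ has bounded first and second derivatives. For some $A\ge0$, the function $\psi_0$ is constant on $(-\infty,-A)$ and on $(A,\infty)$.

**Condition 2.** There are $c_0,r>0$ such that, for all $i$,
$$\mathbb E\psi(\varepsilon_i)=0,\qquad \mathbb E\psi(\varepsilon_i)^2\ge c_0,\qquad m_i:=\frac{d}{dt}\mathbb E\psi(\varepsilon_i+t)\Big|_{t=0}\ge c_0 .$$
Unless $\psi_0=0$, the law of $\varepsilon_i$ has on $[-A-4r,A+4r]$ a density $f_i$ with values in $[c_0,1/c_0]$ and Lipschitz constant at most $1/c_0$.

**Example 1** (Robust regression). The case $\psi_0=0$ is the smooth setting of Huber's conjecture and needs no density. Huber's score $\max\{-A,\min(x,A)\}$ is covered by taking $\psi_1=0$.

**Example 2** (Regression quantiles). Fix $\tau\in(0,1)$ and let $\psi(x)=\tau-1\{x<0\}$. Then $m_i=f_i(0)$, and $\mathbb E\psi(\varepsilon_i)^2=\omega:=\tau(1-\tau)$.

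## 3 Estimation

The estimator $\hat\theta$ is any minimizer of $\sum_i\rho(y_i-x_i^\top\theta)$. Equivalently, the error in the fitted values, $\hat\delta=X(\hat\theta-\theta^*)$, minimizes
$$L(\delta)=\sum_i\{\rho(\varepsilon_i-\delta_i)-\rho(\varepsilon_i)\},\qquad\delta\in\mathcal M .$$

For regression quantiles we also use the linear programming description. Suppose the errors have densities. Then, almost surely, the rows with zero residual at any $\theta$ are linearly independent.

A *basis* is a set $\mathcal B$ of $p$ indices with $X_{\mathcal B}$ invertible. Put $\theta_{\mathcal B}=X_{\mathcal B}^{-1}y_{\mathcal B}$. Define $a_i=1\{y_i<x_i^\top\theta_{\mathcal B}\}$ for $i\notin\mathcal B$, and define $a_i$ for $i\in\mathcal B$ by the moment equation
$$\sum_ix_i(a_i-\tau)=0. \tag{1}$$
The derivative of the criterion at $\theta_{\mathcal B}$ in direction $d$ is
$$\sum_{i\in\mathcal B}\{(1-a_i)(x_i^\top d)_++a_i(x_i^\top d)_-\}.$$

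The minimizers form a polytope whose vertices have the form $\theta_{\mathcal B}$. To break ties, fix a vector $\pi$ such that $X_{\mathcal B}^{-\top}\pi$ has no zero entry for any basis. The *basic solution* is the minimizer with the least value of $\pi^\top\theta$. By the derivative formula it is unique, and it equals $\theta_{\mathcal B}$ exactly when, for each $i\in\mathcal B$,
$$a_i\in(0,1]\ \text{ if }(X_{\mathcal B}^{-\top}\pi)_i>0,\qquad a_i\in[0,1)\ \text{ if }(X_{\mathcal B}^{-\top}\pi)_i<0. \tag{2}$$
This criterion depends on the data only through the signs of the residuals.

## 4 Asymptotic properties

We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the Euclidean and maximum norms, and $\|Y\|_{L^2}=(\mathbb EY^2)^{1/2}$. Define
$$D=\operatorname{diag}(m_i),\qquad K=X(X^\top DX)^{-1}X^\top,\qquad \ell=K\psi(\varepsilon).$$
Thus $\ell$ is the first Newton step from the true parameter. To a nonzero, nonrandom contrast vector $b\in\mathbb R^p$, which may depend on $N$, we attach
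$$u=X(X^\top DX)^{-1}b\in\mathcal M,\qquad\text{so that}\qquad b^\top(\hat\theta-\theta^*)=u^\top D\hat\delta .$$

Two further conditions are used when $hp$ does not vanish.

**Condition 3.** The loss is that of Example 2. Each $\varepsilon_i$ has a distribution function $F_i$ with $F_i(0)=\tau$ and a density $f_i\le1/c_0$. On $[-4r,4r]$, we have $f_i\ge c_0$ and $|f_i'|,|f_i''|\le1/c_0$. We write $m_i'=f_i'(0)$.

**Condition 4.** $p\to\infty$, $hp=O(1)$ and $h\log N\to0$.

### 4.1 Consistency

**Theorem 1.** (i) Under Conditions 1 and 2, if $hp\to0$, then $\|\hat\delta\|=O_p(\sqrt p)$.

(ii) Under Conditions 3 and 4, $\|\hat\delta-\ell\|=o_p(\sqrt p)$.

In both cases $\|\hat\delta\|_\infty=o_p(1)$.

### 4.2 Asymptotic representation

The next theorem contains Huber's conjecture.

**Theorem 2.** Assume Conditions 1 and 2 and $hp\to0$. For every sequence of contrasts and every choice of minimizer,
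$$b^\top(\hat\theta-\theta^*)=\sum_iu_i\psi(\varepsilon_i)+O_p\big\{(h^{1/4}+\sqrt{hp})\,\|u\|\big\}.$$
Consequently, $b^\top(\hat\theta-\theta^*)/\{\sum_iu_i^2\,\mathbb E\psi(\varepsilon_i)^2\}^{1/2}$ converges in distribution to $N(0,1)$.

**Remark 1.** For a sample quantile, $h^{1/4}=N^{-1/4}$ is the exact Bahadur–Kiefer order. The term $\sqrt{hp}$ accounts for a bias, which we now identify.

**Theorem 3.** Assume Conditions 3 and 4. Let $\hat\theta$ be the basic solution, with basis $\mathcal B$ and vector $a$ as in (1). Then
$$b^\top(\hat\theta-\theta^*)=\sum_iu_i\psi(\varepsilon_i)-\frac\omega2\sum_iu_im_i'(K^2)_{ii}-\sum_{i\in\mathcal B}u_i(a_i+\tau-1)+o_p(\|u\|+p\|u\|_\infty).$$

**Remark 2.** The first correction comes from the curvature of $F_i$, and the second from the interpolated observations. For fixed $p$, related second-order terms were obtained by Franguridi et al. (2020). Since $h\ge p/N$, the remainder is $o_p(\|u\|)$ whenever $\|u\|_\infty=O(\|u\|/\sqrt N)$.

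## 5 Applications

### 5.1 Many regressors

Theorem 2 can be applied conditionally on a random design. Independent isotropic sub-Gaussian rows give $h=O_p\{(p+\log N)/N\}$ when $p=o(N)$. Hence $p^2/N\to0$ is enough for every fixed sequence of contrasts of a regression quantile to be asymptotically normal. The conditional error laws may depend on the regressors, subject to Condition 2.

The condition $hp\to0$ cannot be replaced by $hp\le\kappa$ for any $\kappa>0$. Take $p$ groups of odd size $T$, each with its own location parameter, so that $hp=p/T$. Let $\tau=1/2$, and let the errors be identically distributed with $m'\neq0$. Then $a_i=1/2$ on $\mathcal B$ and $(K^2)_{ii}=1/(m^2T)$. If $p/T\to\kappa>0$, Theorem 3 gives
$$m\sqrt N\cdot\frac1p\sum_j(\hat\theta_j-\theta_j^*)\ \xrightarrow{d}\ N\Big(-\frac{m'\sqrt\kappa}{8m^2},\ \frac14\Big).$$

### 5.2 Panels and bipartite networks

Index the $N=nT$ observations by pairs $e=(i,t)$, and consider
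$$\text{(I)}\quad y_{it}=\alpha_i+z_{it}^\top\gamma+\varepsilon_{it},\qquad\qquad\text{(II)}\quad y_{it}=\alpha_i+\beta_t+z_{it}^\top\gamma+\varepsilon_{it},\quad\beta_T=0 .$$
The covariates are nonrandom and have fixed dimension $k$. Model (II) also describes a weighted bipartite network with degree heterogeneity.

The *nodes* are the individuals in (I), and the individuals and periods in (II). Write $e\ni w$ if observation $e$ involves node $w$. Let $d_w$ be the number of such observations and let $M_w=\sum_{e\ni w}m_e$. Let $\tilde z_e$ be the residual from the least squares regression of $z_e$ on the fixed effects, with weights $m_e$. Define
$$\Gamma=\frac1N\sum_em_e\tilde z_e\tilde z_e^\top,\qquad \Sigma=\frac\omega N\sum_e\tilde z_e\tilde z_e^\top,\qquad B_*=-\frac{\omega}{2\sqrt N}\sum_w\frac{d_w}{M_w^2}\sum_{e\ni w}m_e'\tilde z_e .$$

**Theorem 4.** In model (I) or (II), assume Condition 3 and $n\asymp T\to\infty$. Suppose the covariates are uniformly bounded and the smallest eigenvalue of $\Gamma$ is bounded away from zero. Then $B_*=O(1)$, and every minimizer satisfies
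$$\sqrt N(\hat\gamma-\gamma^*)=\Gamma^{-1}B_*+\Gamma^{-1}\frac1{\sqrt N}\sum_e\tilde z_e\psi(\varepsilon_e)+o_p(1).$$
In particular, $\Sigma^{-1/2}\{\sqrt N\,\Gamma(\hat\gamma-\gamma^*)-B_*\}\xrightarrow{d}N(0,I_k)$.

**Remark 3.** The interpolated observations contribute nothing to this limit. In model (I), $B_*$ has the form found by Galvao and Kato (2016) for the smoothed estimator with independent errors. If instead $n/T\to0$ in model (I), then $hp=O(n/T)$, and Theorem 2 gives a centered normal limit with no logarithmic loss.

## 6 Summary and discussion

We have shown that $hp\to0$ suffices for asymptotic normality whether or not the score is smooth, and that regression quantiles can be biased once this condition fails. For panels with $n\asymp T$, the bias of the slope has an explicit formula.

Several questions remain. Our proofs use independent errors, whereas the panel quantile papers cited above also allow serial dependence. We have not studied the estimation of $B_*$, which involves derivatives of the densities. Finally, when both the loss and the errors are symmetric the bias vanishes, and a condition weaker than $hp\to0$ may suffice.

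## 7 Appendix

### 7.1 Preliminaries

The letters $c$ and $C$ denote positive constants that may change between lines. For $\delta\in\mathcal M$ we have $\|\delta\|_\infty\le\sqrt h\|\delta\|$ and $KD\delta=\delta$. Also $K^j\preceq CH$ for $j=1,2,4$.

Let $w_i$ be independent, bounded and centered. Let $\delta\in\mathcal M$ be any random vector with $\|\delta\|\le R$, and let $v$ be nonrandom. Since $|\sum_iv_iw_i\delta_i|\le R\|H(v_iw_i)_i\|$,
$$\Big\|\sum_iv_iw_i\delta_i\Big\|_{L^2}\le CR\sqrt h\,\|v\|. \tag{3}$$

We use the following published results. Let $\chi_i$ be independent random functions with $\chi_i(0)=0$ and Lipschitz constants $\zeta_i$. Let $Z$ be the supremum of $|\sum_i\{\chi_i(\delta_i)-\mathbb E\chi_i(\delta_i)\}|$ over a subset of $\{\delta\in\mathcal M:\|\delta\|\le R\}$.

**(P1)** $\mathbb EZ\le4R(\sum_iH_{ii}\mathbb E\zeta_i^2)^{1/2}$. This follows from symmetrization and contraction [Ledoux and Talagrand (1991), Theorem 4.12].

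**(P2)** If $\zeta_i\le C$, then $\mathbb P(Z\ge\mathbb EZ+s)\le\exp(-cs^2/R^2)$. This is the functional Hoeffding inequality [Wainwright (2019), Theorem 3.26].

**(P3)** The ball $\{\delta\in\mathcal M:\|\delta\|\le R\}$ is covered by $\exp(CR^2h\log N/\eta^2)$ maximum-norm balls of radius $\eta$ with centers in it. This is the dual Sudakov inequality [Ledoux and Talagrand (1991), Section 3.3], since a standard Gaussian vector on $\mathcal M$ has expected maximum norm $O(\sqrt{h\log N})$.

**(P4)** Suppose convex random functions on $\mathbb R^k$ equal $\frac12s^\top\Gamma s-U_N^\top s+o_p(1)$ at each $s$, with $\Gamma\succ0$ fixed and $U_N=O_p(1)$. Then their minimizers equal $\Gamma^{-1}U_N+o_p(1)$ [Hjort and Pollard (1993)].

### 7.2 Proof of Theorem 1

For part (i), let $R=M\sqrt p$, where $M$ is a large constant. Then $R\sqrt h\to0$. By Conditions 1 and 2, $t\mapsto\mathbb E\psi(\varepsilon_i+t)$ has a uniformly Lipschitz derivative near zero. So $\mathbb EL(\delta)\ge c_1\|\delta\|^2$ on the ball of radius $R$ in $\mathcal M$.

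Let $\mathcal E$ be the event that $|L-\mathbb EL|\le c_1R^2/8$ throughout this ball. By (P1) and (P2),
$$\mathbb P(\mathcal E^c)\le e^{-cR^2},\qquad\text{and on }\mathcal E,\quad L(\delta)\ge c_1R^2/8\ \text{ whenever }R/2\le\|\delta\|\le R. \tag{4}$$
As $L$ is convex and $L(0)=0$, every minimizer has norm below $R/2$ on $\mathcal E$. This proves (i).

We prove (ii) in a form that allows profiling. A *slice* is a set $\delta^\circ+\operatorname{col}(W)$, where $W$ consists of all but $O(1)$ columns of $X$, and $\delta^\circ\in\mathcal M$ is nonrandom with $\|\delta^\circ\|=O(1)$. The space $\mathcal M$ is itself a slice.

**Lemma 1.** Under Conditions 3 and 4, every minimizer $\delta$ of $L$ on a slice satisfies $\|\delta-\ell\|=o_p(\sqrt p)$, $\|\delta\|=O_p(\sqrt p)$ and $\|\delta\|_\infty=o_p(1)$.

*Proof.* Write $L(\delta)=-\psi(\varepsilon)^\top\delta+G(\delta)$, where
$$G(\delta)=\sum_iG_i(\delta_i),\qquad G_i(t)=\int_0^t(1\{\varepsilon_i\le s\}-1\{\varepsilon_i\le0\})\,ds .$$
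We first show that $G-\mathbb EG=o_p(p)$ uniformly on the ball of radius $R=M\sqrt p$, for each fixed $M$.

Fix $\eta>0$. By (P3), the ball is covered by $e^{o(p)}$ cells of maximum-norm radius $\eta$. On the cell with center $\bar\delta$, decompose
$$G_i(\delta_i)=G_i(\bar\delta_i)+G_i'(\bar\delta_i)(\delta_i-\bar\delta_i)+\chi_i(\delta_i-\bar\delta_i).$$
After summing and centering, the first term has standard deviation at most $R$. The expected supremum of the second is at most $CR(\sum_iH_{ii}|\bar\delta_i|)^{1/2}=O(R^{3/2})$, because $\sum_iH_{ii}^2\le hp=O(1)$. On $[-\eta,\eta]$, the function $\chi_i$ has Lipschitz constant $1\{|\varepsilon_i-\bar\delta_i|\le\eta\}$. By (P1), the third term contributes at most $CR\sqrt{p\eta}$.

By (P2), the supremum of $|G-\mathbb EG|$ over a cell exceeds its mean by $\eta p$ with probability at most $e^{-c\eta^2p/M^2}$. A union bound over the cells, followed by $\eta\to0$, proves the claim.

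Next, $\|\ell\|=O_p(\sqrt p)$, and Hoeffding's inequality gives $\|\ell\|_\infty=O_p(\sqrt{h\log N})=o_p(1)$. Since $hp=O(1)$, for small fixed $\eta$ all points of $\{\delta\in\mathcal M:\|\delta-\ell\|\le\eta\sqrt p\}$ have $\|\delta\|_\infty\le r$ with probability tending to one.

On this set the Hessian of $-\psi(\varepsilon)^\top\delta+\mathbb EG(\delta)$ has eigenvalues in $[c_0,1/c_0]$. Its gradient along $\mathcal M$ at $\ell$ has norm $O(\|\ell\|_\infty\|\ell\|)=o_p(\sqrt p)$, because $H\{D\ell-\psi(\varepsilon)\}=0$. Therefore, uniformly on this set,
$$c\|\delta-\ell\|^2-o_p(p)\le L(\delta)-L(\ell)\le C\|\delta-\ell\|^2+o_p(p).$$

The slice has bounded codimension in $\mathcal M$ and $K$ has bounded operator norm. So the slice contains a point within $O_p(1)$ of $\ell$. By convexity, its minimizers lie within $\eta\sqrt p$ of $\ell$ with probability tending to one. Finally, $\|\delta\|_\infty\le\|\ell\|_\infty+\sqrt h\|\delta-\ell\|=o_p(1)$. ∎

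### 7.3 Proof of Theorem 2

Assume $\|u\|=1$, and take $R=M\sqrt p$ and $\mathcal E$ as in (4). We take $N$ so large that $R\sqrt h$ is smaller than $r$ and than any fixed constant needed below.

**Step 1: regularization.** Convolve $\psi_0$ with a smooth probability density supported on $[-\eta,\eta]$, where $\eta<r$. This gives $\psi_0^\eta$, the score $\psi^\eta=\psi_0^\eta+\psi_1$, the criterion $L^\eta$, and the slopes $m_i^\eta=\mathbb E(\psi^\eta)'(\varepsilon_i)$. We have $|L^\eta-L|\le CN\eta$. As $\eta\to0$ with $N$ fixed, $m_i^\eta\to m_i$ and $\psi^\eta(\varepsilon_i)\to\psi(\varepsilon_i)$ in $L^2$. None of the constants below depends on $\eta$ or $M$.

Let $\delta^\pm$ minimize
$$L^\eta(\delta)\mp\sqrt\eta\,u^\top D\delta-\eta\log(1-\|\delta\|^2/R^2)\quad\text{over }\{\delta\in\mathcal M:\|\delta\|<R\}. \tag{5}$$
For small $\eta$, (4) gives $\|\delta^\pm\|<R/2$ on $\mathcal E$. The first-order condition then gives
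$$\|H\psi^\eta(\varepsilon-\delta^\pm)\|\le C\sqrt\eta\quad\text{on }\mathcal E. \tag{6}$$
Comparing the values of (5) at $\delta^\pm$ and at any minimizer $\hat\delta$ of $L$ yields
$$u^\top D\delta^--CN\sqrt\eta\le u^\top D\hat\delta\le u^\top D\delta^++CN\sqrt\eta\quad\text{on }\mathcal E. \tag{7}$$

From now on $\delta$ is either $\delta^+$ or $\delta^-$. Put $\sigma=\max_i\|\delta_i\|_{L^2}$, so that $\sigma\le R\sqrt h\le1$.

By the implicit function theorem, $\delta$ is a $C^1$ function of $\varepsilon$. Let $Q$ be an orthonormal basis matrix of $\mathcal M$ and let $\Psi=\operatorname{diag}\{(\psi^\eta)'(\varepsilon_i-\delta_i)\}$. The Jacobian of $\delta$ is $S\Psi$, where $S=Q(Q^\top\Psi Q+\Lambda)^{-1}Q^\top$ and $\Lambda\succ0$ is the Hessian of the last term in (5). The symmetric matrix $P=\Psi^{1/2}S\Psi^{1/2}$ satisfies $0\preceq P\preceq I$. Writing $\partial_j=\partial/\partial\varepsilon_j$, we obtain
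$$\partial_i\delta_i=P_{ii},\qquad\partial_j\delta_i\,\partial_i\delta_j=P_{ij}^2,\qquad\sum_jP_{ij}^2\le P_{ii}\le1. \tag{8}$$

**Step 2: integration by parts.** This step is needed only if $\psi_0\ne0$. Write $I_j=[-A-jr,A+jr]$. Let $V_i(x,t)$ be $C^1$ for $|t|\le r$ and vanish for $x\notin I_3$. Define
$$Y_i=\frac{\partial_xV_i(\varepsilon_i,\delta_i)+P_{ii}\,\partial_tV_i(\varepsilon_i,\delta_i)}{f_i(\varepsilon_i)},$$
with $Y_i=0$ if $\varepsilon_i\notin I_3$. We claim that, for every nonrandom $v\in\mathbb R^N$,
$$\mathbb EY_i=0,\qquad\mathbb E\Big(\sum_iv_iY_i\Big)^2\le C\sum_iv_i^2\,\mathbb E\{(\partial_xV_i)^2+P_{ii}(\partial_tV_i)^2\}. \tag{9}$$

Let $\bar V_i(\varepsilon)=V_i(\varepsilon_i,\delta_i(\varepsilon))$, so that $Y_i=\partial_i\bar V_i/f_i(\varepsilon_i)$. Integrating over $\varepsilon_i$ gives $\mathbb EY_i=0$.

For $i\ne j$, fix the other errors. By Green's theorem,
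$$\iint_{I_4\times I_4}(\partial_i\bar V_i\,\partial_j\bar V_j-\partial_j\bar V_i\,\partial_i\bar V_j)\,d\varepsilon_i\,d\varepsilon_j=\oint\bar V_i\,d\bar V_j=0,$$
since $\bar V_i$ vanishes on two sides of the square and $\bar V_j$ on the other two. With (8), this gives
$$\mathbb EY_iY_j=\mathbb E\Big\{P_{ij}^2\,\frac{\partial_tV_i}{f_i(\varepsilon_i)}\,\frac{\partial_tV_j}{f_j(\varepsilon_j)}\Big\}.$$
Now (9) follows from $2|xy|\le x^2+y^2$ and the last part of (8).

**Step 3: the smooth moment equation.** For nonrandom $v\in\mathbb R^N$, let
$$\mathcal T(v)=\sum_iv_i\{\psi^\eta(\varepsilon_i-\delta_i)-\psi^\eta(\varepsilon_i)+m_i^\eta\delta_i\}.$$
We show that
$$\|\mathcal T(v)\|_{L^2}\le C(\sqrt\sigma+R\sqrt h+R\sigma)\|v\|. \tag{10}$$

Choose a smooth $\phi$ with values in $[0,1]$, equal to one on $I_2$ and zero outside $I_3$. Apply (9) with $V_i(x,t)=t\phi(x)$ and weights $|v_i|$. The variables $\phi'(\varepsilon_i)/f_i(\varepsilon_i)$ are independent, bounded and centered, so (3) applies to them. The two parts of (9) give, in turn,
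$$\mathbb E\,\phi(\varepsilon_i)P_{ii}\le C\sigma,\qquad\Big\|\sum_i|v_i|\phi(\varepsilon_i)P_{ii}\Big\|_{L^2}\le C(\sqrt\sigma+R\sqrt h)\|v\|. \tag{11}$$

Let $g(x,t)=\psi_0^\eta(x-t)-\psi_0^\eta(x)$, and let $\bar g$ be either $g$ or $g^2$. For $|t|\le r$, the function $\bar g$ vanishes for $x\notin I_2$, and $\int|\partial_t\bar g|\,dx\le C$ because $\psi_0$ has bounded variation. Fix a continuous probability density $\kappa$ supported in $I_2$, and set
$$\lambda_i(t)=\int\bar g(x,t)f_i(x)\,dx,\qquad V_i(x,t)=\int_{-\infty}^x\{\bar g(z,t)f_i(z)-\lambda_i(t)\kappa(z)\}\,dz .$$
Then $V_i$ vanishes for $x\notin I_2$, $|\lambda_i(t)|\le C|t|$ and $|\partial_tV_i|\le C\phi(x)$. Hence
$$Y_i=\bar g(\varepsilon_i,\delta_i)-\lambda_i(\delta_i)\kappa(\varepsilon_i)/f_i(\varepsilon_i)+O\{\phi(\varepsilon_i)P_{ii}\}.$$

Taking $\bar g=g^2$ and using $\mathbb EY_i=0$ and (11) gives $\mathbb Eg(\varepsilon_i,\delta_i)^2\le C\sigma$. Now take $\bar g=g$. By (9) and (11), $\|\sum_iv_iY_i\|_{L^2}\le C\sqrt\sigma\|v\|$. Thus, up to an error of $L^2$ norm $C(\sqrt\sigma+R\sqrt h)\|v\|$, the variable $\mathcal T(v)$ equals
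$$\sum_iv_i\Big\{\lambda_i(\delta_i)\frac{\kappa(\varepsilon_i)}{f_i(\varepsilon_i)}+\psi_1(\varepsilon_i-\delta_i)-\psi_1(\varepsilon_i)+m_i^\eta\delta_i\Big\}. \tag{12}$$
If $\psi_0=0$, this holds exactly with the first term omitted.

The derivative $\lambda_i'(t)=-\int(\psi_0^\eta)'(x)f_i(x+t)\,dx$ is bounded and Lipschitz, uniformly in $\eta$. So the expression in braces is $w_i\delta_i+O(\delta_i^2)$, where
$$w_i=\lambda_i'(0)\kappa(\varepsilon_i)/f_i(\varepsilon_i)-\psi_1'(\varepsilon_i)+m_i^\eta .$$
These variables are independent, bounded and centered. Apply (3) to the linear part of (12). For the quadratic part, use $\sum_i|v_i|\delta_i^2\le R(\sum_iv_i^2\delta_i^2)^{1/2}$, whose $L^2$ norm is at most $R\sigma\|v\|$. This proves (10).

**Step 4: the coordinatewise contraction.** By (6), for $v\in\mathcal M$,
$$v^\top D\delta=v^\top\psi(\varepsilon)+\mathcal T(v)+o_\eta(1)\quad\text{on }\mathcal E, \tag{13}$$
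where $o_\eta(1)$ tends to zero in $L^2$ as $\eta\to0$ with $N$ fixed.

Let $v$ be the $j$th column of $K$. Then $v^\top D\delta=\delta_j$ and $\|v\|\le C\sqrt h$. Outside $\mathcal E$ we use $|\delta_j|\le R\sqrt h$. For small $\eta$, (4), (10) and (13) give
$$\sigma\le C\sqrt h\,(1+\sqrt\sigma+R\sqrt h+R\sigma)+R\sqrt h\,e^{-cR^2}\le C\sqrt h+CR\sqrt h\,\sigma .$$
Since $R\sqrt h=M\sqrt{hp}\to0$, it follows that $\sigma\le C\sqrt h$. Then (10) gives $\|\mathcal T(u)\|_{L^2}\le C(h^{1/4}+M\sqrt{hp})$.

Apply (13) with $v=u$ to both $\delta^+$ and $\delta^-$, and use (7) with $\eta$ small enough. For each $x\ge1$, Chebyshev's inequality yields
$$\mathbb P\big\{|u^\top D\hat\delta-u^\top\psi(\varepsilon)|>x(h^{1/4}+M\sqrt{hp})\big\}\le Cx^{-2}+e^{-cM^2}.$$
This proves the representation. The normal limit follows from Lyapunov's theorem, since $\|u\|_\infty\le\sqrt h$. ∎

### 7.4 Proof of Theorem 3

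Minimizing $L$ on a slice is a quantile regression with design $W$, so it has a basic solution.

**Lemma 2.** Assume Conditions 3 and 4. Let $\delta$, $\mathcal B$ and $a$ belong to the basic solution on a slice. For every nonrandom $u\in\mathbb R^N$,
$$\sum_iu_i(\tau-a_i)+u^\top D\delta=u^\top\psi(\varepsilon)-\frac\omega2\sum_iu_im_i'(K^2)_{ii}-\sum_{i\in\mathcal B}u_i(a_i+\tau-1)+o_p(\|u\|+p\|u\|_\infty).$$

Theorem 3 is the case where the slice is $\mathcal M$ and $u\in\mathcal M$. The first sum then vanishes by (1).

*Proof.* Put $U_i=F_i(\varepsilon_i)$ and $s_i=F_i(\delta_i)$. Let $\mathcal G$ be generated by $\mathcal B$, $\varepsilon_{\mathcal B}$ and $a$.

By (2), once a basis and its errors are fixed, the event that this basis and a given sign pattern are selected is either empty or a product of half-lines in the other errors. Hence, given $\mathcal G$, the $U_i$ with $i\notin\mathcal B$ are independent. Each is uniform on $(0,s_i)$ if $a_i=1$, and on $(s_i,1)$ if $a_i=0$. For $i\in\mathcal B$ we have $U_i=s_i$.

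Fix a small $\eta>0$. Define a continuous function $\Phi$ on $[0,1]$ by
$$\Phi(s)=s(1-s)\ \text{ if }|s-\tau|\le\eta,\qquad\Phi(s)=\min(s,\tau)-s\tau\ \text{ if }|s-\tau|\ge2\eta,$$
with linear interpolation in between. Let $g=-\Phi'$. Then $|g|\le3$, $\mathbb Eg(U_i)=0$, and $g(U_i)=\psi(\varepsilon_i)$ unless $|U_i-\tau|\le2\eta$. So $\sum_iu_i\{g(U_i)-\psi(\varepsilon_i)\}$ has second moment at most $C\eta\|u\|^2$.

The event $\max_i|s_i-\tau|<\eta$ lies in $\mathcal G$, and its probability tends to one by Lemma 1. On this event, the average of $g$ is $s_i-1$ over $(0,s_i)$ and $s_i$ over $(s_i,1)$, while $g(s_i)=2s_i-1$. Therefore
$$\mathbb E\{g(U_i)\mid\mathcal G\}=s_i-a_i+1\{i\in\mathcal B\}(a_i+s_i-1).$$
For $i\notin\mathcal B$ we have $g(U_i)=\tau-a_i$ unless $|U_i-\tau|\le2\eta$, so each conditional variance is at most $C\eta$. Since $\eta$ is arbitrary,
$$u^\top\psi(\varepsilon)=\sum_iu_i(s_i-a_i)+\sum_{i\in\mathcal B}u_i(a_i+s_i-1)+o_p(\|u\|). \tag{14}$$

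Now expand $s_i=\tau+m_i\delta_i+\frac12m_i'\delta_i^2+O(|\delta_i|^3)$. By Lemma 1, at a cost of $o_p(p\|u\|_\infty)$ we may drop the cubic terms, replace $\delta_i^2$ by $\ell_i^2$, and replace $s_i$ by $\tau$ in the last sum of (14).

Finally, $\sum_iu_im_i'\ell_i^2$ is a quadratic form in independent bounded centered variables. Its mean is $\omega\sum_iu_im_i'(K^2)_{ii}$. Its variance is at most
$$C\sum_{i,j}|u_iu_j|\{(K^2)_{ij}\}^2\le C\sum_iu_i^2(K^4)_{ii}\le Ch\|u\|^2 .$$
This proves the lemma. ∎

### 7.5 Proof of Theorem 4

Write $X=[W,Z]$, where $W$ holds the $q\asymp n$ fixed-effect columns. Call their nodes *free*; only period $T$ in (II) is not free. Let $H_W$ and $K_W$ be the analogues of $H$ and $K$ for $W$. In (II),
$$(H_W)_{it,js}=1\{i=j\}/T+1\{t=s\}/n-1/N, \tag{15}$$
and in (I) only the first term is present. For every node $w$, we have $\sum_{e\ni w}m_e\tilde z_e=0$.

**The design.** The $\tilde z_e$ are bounded. This is clear in (I). In (II), let $\bar\alpha_i+\bar\beta_t$ be the weighted fit to one coordinate of $z$. The normal equations give $\bar\alpha_i=\sum_t(m_{it}/M_i)(z_{it}-\bar\beta_t)$, with weights at least $c/T$. Writing $\operatorname{osc}$ for maximum minus minimum, we get $\operatorname{osc}\bar\alpha\le C+(1-c)\operatorname{osc}\bar\beta$, and symmetrically for $\bar\beta$. So both oscillations are bounded, and hence so is the fit.

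Since $K=K_W+N^{-1}\tilde Z\Gamma^{-1}\tilde Z^\top$ and $H\preceq CK$, we have $h=O(1/n)$. Thus Condition 4 holds, and $B_*=O(1)$.

**Diagonal approximation.** Put $\xi_w=M_w^{-1}\sum_{e\ni w}\psi(\varepsilon_e)$ and $\ell^0_e=\sum_{w:\,e\ni w}\xi_w$. In (I), $K_W\psi(\varepsilon)=\ell^0$. In (II),
$$K_W\psi(\varepsilon)-\ell^0=K_W\{\psi(\varepsilon)-D\ell^0\}.$$
The array in braces has row sums $-\sum_tm_{it}\xi_t$ and column sums $-\sum_im_{it}\xi_i$, each with second moment $O(1)$. By (15) and the formula for $K$, we get $\mathbb E\|\ell-\ell^0\|^2=O(1)$ in both models.

Also $\mathbb E(\ell_e^0)^2=\omega\sum_{w:\,e\ni w}d_w/M_w^2+O(n^{-2})$ and $\mathbb E\ell_e^2=\omega(K^2)_{ee}$. The Cauchy–Schwarz inequality now gives
$$-\frac{\omega}{2\sqrt N}\sum_e\tilde z_em_e'(K^2)_{ee}=B_*+O(n^{-1/2}). \tag{16}$$

**Profiling.** Fix $s\in\mathbb R^k$ and set $\gamma=\gamma^*+s/\sqrt N$. Minimizing over the fixed effects means minimizing $L$ on the slice $Zs/\sqrt N+\operatorname{col}(W)$. Take its basic solution, with $\pi_w=1$ for individuals and $\pi_w=-1$ for periods. Section 7.6 checks that this $\pi$ is admissible and proves the following lemma.

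**Lemma 3.** For this solution, $\sum_{e\in\mathcal B}\tilde z_e(a_e+\tau-1)=o_p(n)$.

The profiled criterion is convex in $s$. By (1), it has the subgradient $-Q_c(s)$, where
$$Q_c(s)=N^{-1/2}\sum_ez_e(\tau-a_e)=N^{-1/2}\sum_e\tilde z_e(\tau-a_e).$$
Apply Lemma 2 to the columns of $\tilde Z/\sqrt N$, and note that $N^{-1/2}\tilde Z^\top D\delta=\Gamma s$. With (16) and Lemma 3, this gives
$$Q_c(s)=U_N-\Gamma s+o_p(1),\qquad U_N=B_*+N^{-1/2}\sum_e\tilde z_e\psi(\varepsilon_e).$$

The increment of a convex function along a segment lies between the left and right Riemann sums of its subgradients. Hence the profiled criterion, minus its value at $s=0$, equals $\frac12s^\top\Gamma s-U_N^\top s+o_p(1)$. Applying (P4) along subsequences on which $\Gamma$ converges proves the representation. The normal limit follows from Lyapunov's theorem. ∎

### 7.6 Proof of Lemma 3

We show that, up to a factor $e^{o(n)}$, the law of $\mathcal B$ is dominated by one in which each free node picks an observation independently. Under that law the sum concentrates exponentially.

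**Step 1: the bases.** In (I), a basis contains one observation $\varphi(w)$ for each individual $w$. In (II), it is a spanning tree of the complete bipartite graph. We root the tree at period $T$ and let $\varphi(w)$ be the edge from $w$ to its parent. In both cases $|\det W_{\mathcal B}|=1$.

More generally, let $\varphi$ assign to each free node any observation involving it. In (II), draw an arrow from $w$ to the other endpoint of $\varphi(w)$; in (I) there are no arrows. Let $S_w$ be the set of nodes from which $w$ can be reached, including $w$. This set does not depend on $\varphi(w)$.

For a basis, $\varphi(w)$ is the only basis observation with exactly one node in $S_w$. Multiply the equations $W_{\mathcal B}^\top x=\pi$ by the signs $\pi_v$ and sum over $v\in S_w$. This gives $\pi_wx_{\varphi(w)}=|S_w|$, so $\pi$ is admissible. The same operation on (1) gives
$$\pi_wa_{\varphi(w)}\equiv\tau\sum_{v\in S_w}\pi_vd_v\pmod 1 .$$
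By (2), therefore, $a_{\varphi(w)}=a(w,S_w)$ for a nonrandom function $a(\cdot,\cdot)$ with values in $[0,1]$.

**Step 2: the law of the basis.** By Lemma 1, there is $\eta_n\to0$ with $\eta_n\ge n^{-1/2}$ such that $\|\delta\|_\infty\le\eta_n$ with probability tending to one. Since $\varepsilon_e=\delta_e$ on $\mathcal B$, Chernoff's bound shows that, with probability tending to one, every node lies in at most $C\eta_nn$ basis observations.

Let $\mathcal F$ be the event that both properties hold and $\|\delta\|\le M\sqrt n$. Its probability is arbitrarily close to one for large fixed $M$. By (15), any basis that can occur on $\mathcal F$ has $\|(H_W)_{\mathcal B\mathcal B}\|_{\rm op}=o(1)$. Hence
$$\sum_{e\in\mathcal B}|x_e|^2=o(\|x\|^2)\quad\text{uniformly over real or complex }x\in\operatorname{col}(W). \tag{17}$$

Fix such a basis. Write $\delta=Zs/\sqrt N+W\vartheta$ and change variables from $\varepsilon_{\mathcal B}=\delta_{\mathcal B}$ to $\vartheta$. This gives
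$$\mathbb P(\mathcal B\text{ is selected},\ \mathcal F)\le e^{o(n)}\prod_{e\in\mathcal B}m_e\int\mathbb P_\vartheta\{W^\top(a-\tau\mathbf 1)=0\}\,d\vartheta. \tag{18}$$
The integral is over $\|\delta\|\le M\sqrt n$, $\|\delta\|_\infty\le\eta_n$. Under $\mathbb P_\vartheta$, the $a_e$ with $e\notin\mathcal B$ are independent Bernoulli variables with means $F_e(\delta_e)$, and $a_{\mathcal B}$ is fixed as in Step 1. All estimates below are uniform in $\mathcal B$ and $\vartheta$.

Tilt this law by $\exp\{\lambda^\top(a-\tau\mathbf 1)\}$, where $\lambda=-\omega^{-1}H_WDW\vartheta$. This factor equals one on the event in (18). By (15), $\|\lambda\|_\infty=o(1)$ and $\|\lambda\|=O(\sqrt n)$. By (17), $\sum_{\mathcal B}|\lambda_e|=o(n)$. Consequently,
$$\log\mathbb E_\vartheta e^{\lambda^\top(a-\tau\mathbf 1)}=\lambda^\top DW\vartheta+\frac\omega2\|\lambda\|^2+o(n)=-\frac{\|H_WDW\vartheta\|^2}{2\omega}+o(n). \tag{19}$$
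We claim that the tilted probability of the event is at most
$$e^{o(n)}\prod_{w\text{ free}}(2\pi\omega d_w)^{-1/2}. \tag{20}$$
Here and in the rest of this step, $\pi$ is the usual constant.

We use Fourier inversion, as in the enumeration of matrices with given margins [e.g., Barvinok and Hartigan (2013)]. The tilted variances are $\omega+o(1)$, so each characteristic function is at most $\exp\{-(\omega-o(1))(1-\cos x)\}$ in modulus. In (I), (20) follows from
$$\frac1{2\pi}\int_{-\pi}^{\pi}e^{-y(1-\cos x)}\,dx=(1+o(1))(2\pi y)^{-1/2},\qquad y\to\infty. \tag{21}$$

In (II), apply (17) to the array $e^{\mathrm ix_i}-e^{-\mathrm ix_t'}$ to restore the basis observations. The probability is then at most the average over all angles of
$$\exp\Big[-(\omega-o(1))\sum_{i,t}\{1-\cos(x_i+x_t')\}\Big]\le\exp\{-(\omega-o(1))N(1-r_1r_2)\},$$
where $r_1=|n^{-1}\sum_ie^{\mathrm ix_i}|$ and $r_2=|T^{-1}\sum_te^{\mathrm ix_t'}|$. Rotation invariance lets us average over $x_T'$ as well.

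The region $\min(r_1,r_2)\le1-n^{-1/2}$ contributes at most $e^{-cn^{3/2}}$, which is negligible in (20). Elsewhere,
$$1-r_1r_2\ge(1-n^{-1/2})\{(1-r_1)+(1-r_2)\},$$
so the bound factorizes. Now $n(1-r_1)=\min_x\sum_i\{1-\cos(x_i-x)\}$. Restricting $x$ to $n$ equally spaced angles changes the exponent by $O(1)$. Summing over these angles and using (21) bounds the first factor by $e^{o(n)}(2\pi\omega T)^{-n/2}$. The second factor is treated in the same way, and (20) follows.

Let $J=W^\top DW$. The Gaussian integral arising from (19) is $(2\pi\omega)^{q/2}\det(W^\top W)^{1/2}/\det J$. Hadamard's inequality gives $\det(W^\top W)\le\prod_{w\text{ free}}d_w$.

We also have $\det J\ge n^{-C}\prod_{w\text{ free}}M_w$. In (I) the matrix $J$ is diagonal. In (II), scale $J$ to have unit diagonal and write its eigenvalues as $1+\nu_j$. Then $\sum_j\nu_j=0$ and $\sum_j\nu_j^2=O(1)$. Also $1+\nu_j\ge cn^{-2}$, because $\beta_T=0$ implies $\|W\vartheta\|^2\ge c\|\vartheta\|^2/n$. Only $O(1)$ of the $\nu_j$ are below $-1/2$, and the others satisfy $\log(1+\nu_j)\ge\nu_j-\nu_j^2$. This proves the determinant bound.

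Substituting into (18) gives
$$\mathbb P(\mathcal B\text{ is selected},\ \mathcal F)\le e^{o(n)}\prod_{w\text{ free}}\frac{m_{\varphi(w)}}{M_w}=e^{o(n)}\,\mathbb Q(\varphi). \tag{22}$$
Under $\mathbb Q$, the $\varphi(w)$ are independent and $\mathbb Q\{\varphi(w)=e\}=m_e/M_w$ for $e\ni w$.

**Step 3: concentration under $\mathbb Q$.** Fix $\epsilon>0$ and a large integer $k_0$. Call $w$ *small* if $|S_w|\le k_0$, and *large* otherwise. Consider
$$\sum_{w\text{ small}}\tilde z_{\varphi(w)}\{a(w,S_w)+\tau-1\}.$$
This sum has mean zero, since $S_w$ is independent of $\varphi(w)$ and $\sum_{e\ni w}m_e\tilde z_e=0$. Adding or deleting one arrow can affect only the first $k_0$ nodes downstream, because later ones are large either way. So changing one $\varphi(w)$ changes at most $2k_0+1$ terms. By the bounded differences inequality, the norm of the sum exceeds $\epsilon q$ with probability exponentially small in $q$.

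It remains to count the large nodes, which occur only in (II). In a tree, the minimal large nodes have disjoint sets $S_w$. So there are at most $q/k_0$ of them, and every large node is reached from one of them.

Fix a set of at most $q/k_0$ starting nodes. Follow the arrows from each in turn, stopping at the root or at a node already visited. The paths alternate between individuals and periods. Hence, once $\epsilon q/2$ nodes have been visited, each side contains at least $\epsilon q/8$ of them, provided $k_0\ge4/\epsilon$. Every further arrow then stops its path with conditional probability at least $c\epsilon$.

At most $q/k_0$ paths can stop. For large $k_0$, Chernoff's bound therefore shows that $\epsilon q$ nodes are visited with probability at most $e^{-c\epsilon^2q}$. There are at most $(ek_0)^{q/k_0}$ starting sets. For $k_0$ large enough, the $\mathbb Q$-probability that $\varphi$ is a tree with more than $\epsilon q$ large nodes is thus exponentially small in $q$.

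Together, these bounds show that the bases with $\|\sum_{\mathcal B}\tilde z_e(a_e+\tau-1)\|>C\epsilon q$ have $\mathbb Q$-probability at most $e^{-c(\epsilon)n}$. By (22), the probability that one of them is selected and $\mathcal F$ occurs tends to zero. Since $\epsilon$ and $M$ are arbitrary, the lemma follows. ∎
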